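\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\db}{\bar\partial}
\newcommand{\dd}{\partial}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\oo}{\mathcal O}
\newcommand{\eb}{\mathcal E}
\newcommand{\vb}{\mathcal V}
\newcommand{\mbar}{\overline M}
\newcommand{\hp}{H_{par}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\rank}{rank}
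\DeclareMathOperator{\pardeg}{pardeg}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Hom}{Hom}

\title[Hermitian-Einstein metrics of polynomial growth]{Hermitian-Einstein Metrics of Polynomial Growth and Measurable Parabolic Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify all Hermitian-Einstein metrics of polynomial growth on a holomorphic vector bundle, or a reflexive sheaf, over a Zariski open subset of a compact Gauduchon manifold. They correspond to polystable measurable parabolic structures, whose weights may vary along the divisor and whose flags need not be holomorphic. The divisor may have arbitrary singularities, no curvature bound is assumed, and the correspondence fails for every faster rate of growth.
\end{abstract}

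\maketitle
\tableofcontents

\section{Introduction}

By the Kobayashi-Hitchin correspondence, a holomorphic vector bundle carries a Hermitian-Einstein metric exactly when it is polystable. This is due to \cite{NS,Do85,UY} on compact K\"ahler manifolds and to \cite{Bu,LY} on compact Gauduchon manifolds.

Metrics which degenerate along a divisor $D$ are traditionally described by a parabolic structure, that is, by holomorphic flags over $D$ with constant weights. The correspondence for such objects was found on curves by Mehta and Seshadri \cite{MS}. Biquard \cite{Bi}, Li-Narasimhan \cite{LN} and Steer-Wren \cite{SW} treated K\"ahler surfaces. In higher dimension, with normal crossings, Li \cite{Li} used conical base metrics, Mochizuki \cite{Mo} treated Higgs bundles on projective manifolds, and Jiang-Li \cite{JL25,JL26} treated reflexive sheaves on K\"ahler manifolds. The work closest to ours is that of X.~Li and Tian \cite{LT25}. They proved the correspondence on Gauduchon surfaces when $D$ has simple normal crossings, and in every dimension when $D$ is smooth. They also announced the normal crossing case in higher dimension, and have since studied the moduli spaces on surfaces \cite{LT26}.

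In all these results the type of the singularity is chosen beforehand, and the resulting metric has polynomial growth. In dimension at least two, most Hermitian-Einstein metrics of polynomial growth do not arise in this way. On the trivial line bundle, for instance, one can take $e^u$, where $u$ is the potential of any bounded density on $D$. It is natural to ask for a correspondence which accounts for all of them.

In this paper we prove such a correspondence. A \emph{measurable parabolic structure} attaches real weights $\alpha_1(x)\le\dots\le\alpha_r(x)$ and a finite jet of a holomorphic frame to almost every $x\in D$. When $\alpha_r(x)-\alpha_1(x)\le1$, this is just a weighted flag in the fibre at $x$. The weights are bounded and measurable, and the jets satisfy an approximate Whitney condition whose exponents are the differences of the weights. Precise definitions are in Section 2.

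\begin{theorem}\label{main}
Let $(\mbar,\omega)$ be a compact connected Gauduchon manifold of dimension $n\ge2$, let $\Sigma\subsetneq\mbar$ be a nonempty closed analytic subset, and let $D$ be its divisorial part. Let $\eb$ be a reflexive sheaf on $\mbar$ which is locally free on $M:=\mbar\setminus\Sigma$.

Every Hermitian-Einstein metric of polynomial growth on $\eb|_M$ is compatible with a unique measurable parabolic structure on $\eb$, and this structure is polystable.

Conversely, every polystable measurable parabolic structure admits a compatible Hermitian-Einstein metric. Two such metrics have the same Chern connection and differ by an automorphism of $\eb(*D)$ preserving the structure. In the stable case they differ by a constant factor.
\end{theorem}

The main work is the following classification of singularities, which does not involve stability.

\begin{theorem}\label{types}
In the same setting, measurable parabolic structures on $\eb$ are in bijection with the smooth metrics $H$ on $\eb|_M$ having polynomial growth and bounded $|\Lambda_\omega F_H|_H$, taken up to mutual boundedness.
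\end{theorem}

For the usual range of weights we obtain the following statement. It contains Theorems 1.1 and 1.2 of \cite{LT25}, see Remark \ref{recover}.

\begin{corollary}\label{flags}
Let $\eb$ be a vector bundle and let $\Sigma=D$ be any reduced divisor. On each component of $D_{reg}$ choose a flag of $C^1$ complex subbundles of $\eb$, with ordered measurable weights in $[0,1]$. These data form a measurable parabolic structure, so they admit a compatible Hermitian-Einstein metric if and only if they are polystable. If the weights lie in $[0,1)$ and $\eb$ is indecomposable, this happens if and only if they are stable.
\end{corollary}

\begin{corollary}\label{every}
If $D\ne\varnothing$, then for every $\eb$ as in Theorem \ref{main}, however unstable, $\eb|_M$ carries a Hermitian-Einstein metric of polynomial growth with irreducible Chern connection.
\end{corollary}

The hypotheses are sharp in two respects. A $C^1$ subbundle across which the weights jump by more than $1$ must be holomorphic (Proposition \ref{gap}). Moreover, Theorem \ref{main} becomes false if any growth faster than polynomial is allowed (Proposition \ref{sharp}). Unlike the metrics of \cite{JL25}, ours have infinite Yang-Mills energy in general, and we prove no Chern number inequality.

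For existence we follow the plan of \cite{LT25}: we construct an initial metric with bounded mean curvature, compare parabolic and analytic degrees, and apply the extension by Zhang-Zhang-Zhang \cite{ZZZ} of Simpson's theorem \cite{Si}. The initial metric has to be built differently. We combine Whitney's methods \cite{Wh34,Wh51} with an $L^1$ approximation of the weights, an idea from the theory of semilinear equations with measure data \cite{BLOP,BMP}. Related singularities of harmonic maps were studied by Y.~Y.~Li and Tian \cite{YLT}. In the other direction we prove a theorem of Fatou type, which produces an asymptotically orthogonal holomorphic frame at almost every point of $D$.

The paper is arranged as follows.

Section 2 contains the definitions and the construction of the initial metric.

Section 3 proves the Fatou theorem and Theorem \ref{types}.

Section 4 identifies parabolic stability with analytic stability.

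Section 5 proves Theorem \ref{main}, its corollaries and the sharpness statements.

Section 6 is an appendix with the analytic lemmas used along the way.

\section{Preliminary}

We keep the notation of Theorem \ref{main} and put $r=\rank\eb$. Set
\[
dV=\omega^n/n,\qquad dS=\omega^{n-1}|_D,\qquad \Delta=\ii\Lambda_\omega\dd\db,\qquad \Phi(H)=\ii\Lambda_\omega F_H .
\]
The metric $H$ is Hermitian-Einstein if $\Phi(H)=\lambda\id$ for a constant $\lambda$. We write $|\Phi(H)|$ for the operator norm with respect to $H$, and we identify a function $f$ with the measure $f\,dV$. Thus $\Delta\log|z|^2=2\pi\,dS$ for a reduced local equation $z$ of $D$. Since $\dd\db\omega^{n-1}=0$, a measure on $\mbar$ is of the form $\Delta u$ exactly when its total mass is zero.

If $v_1,\dots,v_k$ is a holomorphic frame of a subbundle with orthogonal projection $\Pi$, the Chern-Weil formula reads
\begin{equation}\label{CW}
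\Delta\log|v_1\wedge\dots\wedge v_k|_H^2=|\db\Pi|_H^2-\tr(\Pi\,\Phi(H)).
\end{equation}
We measure the pointwise distance between two metrics by
\[
\delta(H,H')=\max_{v\ne0}\big|\log(|v|^2_{H'}/|v|_H^2)\big|.
\]
For every constant $\lambda$ we have, in the sense of distributions,
\begin{equation}\label{Kato}
\Delta\delta(H,H')\ge-|\Phi(H)-\lambda|-|\Phi(H')-\lambda| .
\end{equation}
Indeed, apply \eqref{CW} to the identity section of $\Hom((S^k\eb,H),(S^k\eb,H'))$, divide by $k$ and let $k\to\infty$. This gives the inequality for the logarithm of the largest eigenvalue of $H^{-1}H'$. Then exchange $H$ and $H'$ and take the maximum.

We fix a background metric as in \cite{BS}. Take a composition of blow-ups $\varpi:\widetilde M\to\mbar$ with smooth centres over $\Sigma$ such that $\varpi^*\eb/\text{torsion}$ is locally free and $\varpi^{-1}(\Sigma)$ is a divisor. Let $K$ be a smooth metric on this bundle. Let $Z$ be the union of $D_{sing}$ and the image of the exceptional locus. It has codimension at least two, $K$ is smooth on $\mbar\setminus Z$, and $D^\circ:=\Sigma\setminus Z$ is a smooth open subset of $D$ of full measure.

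There is an effective divisor $D'$, whose support is the exceptional locus, such that $\oo(-D')$ is relatively ample. For the canonical sections and suitable smooth norms, put
\[
\ell=-\log\|\sigma_D\|^2-\log\|\sigma_{D'}\|^2\ge1 ,
\]
so that $C\omega-\ii\dd\db\ell$ extends from $M$ to a Hermitian metric on $\widetilde M$. Then $\ell$ is comparable to $1+|\log\dist(\cdot,\Sigma)|$, and $-\ell$ is quasi-plurisubharmonic on $\mbar$. A closed positive $(1,1)$-current has no mass on $Z$. Hence
\begin{equation}\label{ell}
\nabla\ell,\ (\Delta\ell)|_M\in L^1,\qquad \Delta\ell=(\Delta\ell)|_M-2\pi\,dS .
\end{equation}
We also have $|\Phi(K)|\le C(C-\Delta\ell)$ on $M$, so $|\Phi(K)|\in L^1$.

\begin{definition}
A smooth metric $H$ on $\eb|_M$ has \emph{polynomial growth} if $\delta(H,K)\le C\ell$.
\end{definition}

If $\eb$ is a bundle and $\Sigma=D$, then $K$ is any smooth metric on $\mbar$, and the condition says that $H$ and $H^{-1}$ are bounded by a negative power of $\|\sigma_D\|$. On a common resolution one sees that any morphism $\eb(*D)\to\eb'(*D)$ has norm at most $e^{C\ell}$ for the background metrics. So polynomial growth does not depend on $K$, and it is preserved by passing to direct sums and direct summands of $\eb(*D)$.

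Fix a small ball $B_0\Subset M$ and let $G$ be the Dirichlet Green operator of $-\Delta$ on $\Omega=\mbar\setminus\overline{B_0}$. Its kernel is nonnegative and $O(\dist^{2-2n})$, with gradient $O(\dist^{1-2n})$. In the interior it is at least $c\dist^{2-2n}$ near the diagonal. By the properties of $\ell$ and the maximum principle,
\begin{equation}\label{Gell}
G(dS)+G|\Phi(K)|\le C\ell .
\end{equation}

Near a point of $D^\circ$ we use holomorphic coordinates in which $D$ is a hyperplane $\{z=0\}$, and $B_t(x)$ is the coordinate ball. A property holds on \emph{most} of $B_t(x)$, or of $D\cap B_t(x)$, if the proportion of points where it holds tends to $1$ as $t\to0$. We often use the Remez inequality: a polynomial of degree at most $d$ which is bounded by $1$ on a proportion $c$ of a ball is bounded by $C(n,d,c)$ on that ball.

\subsection{Parabolic stability}

\begin{definition}
Let $x\in D^\circ$, let $e=(e_1,\dots,e_r)$ be a germ of holomorphic frame of $\eb$ at $x$, and let $\alpha\in\R^r$. The \emph{parabolic jet} defined by $(e,\alpha)$ is the function
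\[
\nu\Big(\sum f_je_j\Big)=\min_j\,(\ord_xf_j+\alpha_j)
\]
on $\eb(*D)_x$. Here $\ord_x$ is the vanishing order at the point $x$, extended to $\oo_x[1/z]$. The \emph{model metric} $H_{e,\alpha}$ has the matrix $\diag(|z|^{2\alpha_j})$ in the frame $e$.
\end{definition}

We extend $\nu$ to exterior powers by giving $e_{i_1}\wedge\dots\wedge e_{i_k}$ the weight $\alpha_{i_1}+\dots+\alpha_{i_k}$. If $e'=eg$, then $(e,\alpha)$ and $(e',\alpha')$ define the same jet if and only if
\begin{equation}\label{same}
\ord_xg_{ij}\ge\alpha_j'-\alpha_i,\qquad \ord_x(g^{-1})_{ij}\ge\alpha_j-\alpha'_i .
\end{equation}
In particular, $e$ may be replaced by its Taylor polynomial of any degree $\ge\max|\alpha_i-\alpha_j|$. If this maximum is at most $1$, the jet is the same thing as a weighted flag in the fibre.

\begin{lemma}\label{model}
For $0\ne v\in\Lambda^k\eb(*D)_x$ we have $\fint_{B_t(x)}\big|\log|v|_{H_{e,\alpha}}-\nu(v)\log t\big|=O(1)$. If $(e,\alpha)$ and $(e',\alpha')$ define the same jet, then $\fint_{B_t(x)}\delta(H_{e,\alpha},H_{e',\alpha'})=O(1)$.
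\end{lemma}

\begin{proof}
Rescaling shows that $\fint_{B_t(x)}|\log|f|-\ord_xf\cdot\log t|=O(1)$ for a nonzero germ $f$. This gives the first claim. By \eqref{same}, $\delta(H_{e,\alpha},H_{e',\alpha'})\le C+C\log(t/|z|)$ on $B_t(x)$, which gives the second.
\end{proof}

So the extension of $\nu$ to exterior powers depends only on the jet. Once the weights are ordered increasingly, they also depend only on the jet, because $\alpha_1+\dots+\alpha_k$ is the minimum of $\nu$ on $\Lambda^k\eb_x$.

\begin{definition}
A \emph{measurable parabolic structure} on $\eb$ is a family of parabolic jets $\nu=(\nu_x)$, given for almost every $x\in D^\circ$ and taken up to null sets, which can be defined by pairs $(e^x,\alpha(x))$ with the following properties.
\begin{itemize}
\item[(M)] The weights $\alpha_1\le\dots\le\alpha_r$ are bounded and measurable. In local coordinates and trivializations, the Taylor coefficients of $e^x$ at $x$ are measurable in $x$.
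\item[(W)] For almost every $x$ and every $\varepsilon>0$, the following holds for most $y\in D\cap B_t(x)$. The frame $e^y$ is defined on $B_t(x)$, and $e^y=e^xg^{xy}$ with
\[
|g^{xy}_{ij}|\le t^{\alpha_j(x)-\alpha_i(x)-\varepsilon}\quad\text{on }B_t(x).
\]
\end{itemize}
\end{definition}

\begin{remark}\label{indep}
Condition (W) does not depend on the measurable choice of frames. Let $e^yq_y$ be another choice. Up to a null set, $D^\circ$ is a countable union of measurable sets $S$ on which $\alpha$ oscillates by less than $\varepsilon$ and $e^y,q_y^{\pm1}$ are holomorphic and uniformly bounded on balls of a fixed radius. By \eqref{same}, for $x,y\in S$ with $|x-y|<t$ and $t$ small, we have $|(q_y^{\pm1})_{ij}|\le Ct^{\alpha_j(x)-\alpha_i(x)-2\varepsilon}$ on $B_t(x)$. At density points of $S$, the matrix $q_x^{-1}g^{xy}q_y$ therefore satisfies (W) with $6\varepsilon$ in place of $\varepsilon$.
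\end{remark}

A saturated subsheaf $\vb\subset\eb$ of rank $k$ is a subbundle near almost every $x\in D$. Let $\nu_x(\det\vb)$ be the value of $\nu_x$ on a local generator of $\det\vb\subset\Lambda^k\eb$. This is a bounded measurable function of $x$.

\begin{definition}
The \emph{parabolic degree} of $\vb$ is
\[
\pardeg_\omega\vb=\deg_\omega\vb+\int_D\nu_x(\det\vb)\,dS,\qquad \deg_\omega\vb=\int_{\mbar}c_1^{BC}(\det\vb)\wedge\omega^{n-1},
\]
and its \emph{slope} is $\pardeg_\omega\vb/\rank\vb$. The structure $\nu$ is \emph{stable} if every saturated $\vb$ with $0<\rank\vb<r$ has smaller slope than $\eb$. It is \emph{polystable} if there are saturated subsheaves $\vb_i$, with stable structures $\nu^i$ of a common slope, such that $\eb(*D)=\bigoplus\vb_i(*D)$ and $\nu_x(\sum v_i)=\min\nu_x^i(v_i)$ for almost every $x$.
\end{definition}

If $\alpha_r-\alpha_1\le1$, we may choose $e^x$ so that some of its members span $\vb$. Then $\nu_x(\det\vb)$ is the sum of the weights induced by the flag on the fibre of $\vb$. For classical parabolic bundles, the degree and the notion of stability are therefore the usual ones.

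\subsection{Metrics compatible with the parabolic structure}

\begin{definition}
A smooth metric $H$ on $\eb|_M$ has \emph{residue} $\nu$ if, for almost every $x\in D^\circ$,
\begin{equation}\label{res}
\fint_{B_t(x)}\delta(H,H_{e^x,\alpha(x)})=o(|\log t|).
\end{equation}
It is \emph{compatible} with $\nu$ if moreover it has polynomial growth and $|\Phi(H)|$ is bounded.
\end{definition}

By Lemma \ref{model}, this does not depend on the frames, and the residue is unique:
\begin{equation}\label{formula}
\nu_x(v)=\lim_{t\to0}\frac1{\log t}\fint_{B_t(x)}\log|v|_H .
\end{equation}

We shall constantly use Lemma \ref{log} of the Appendix. It attaches a bounded density $\theta_u$ on $D$ to each function $u=O(\ell)$ whose Laplacian on $M$ has an integrable lower bound. The part of $\Delta u$ carried by $\Sigma$ is $2\pi\theta_u\,dS$, and $u$ is close in mean to $\theta_u(x)\log t^2$ on $B_t(x)$.

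\begin{proposition}\label{compare}
Let $Y\subset\mbar$ be open, and let $H$ and $H'=Hh$ be compatible with $\nu$ over $Y$. Then, locally on $Y$, the two metrics are mutually bounded and $|\db h|_H\in L^2$.
\end{proposition}

\begin{proof}
Lemma \ref{log} applies to $u=\delta(H,H')$ by \eqref{Kato}, and $\theta_u=0$ by \eqref{res}. Hence $\Delta u\ge-C$ on all of $Y$, and $u$ is locally bounded. The Bochner formula now gives $\Delta\tr h\ge c|\db h|_H^2-C$ locally. Apply Lemma \ref{log} to $\tr h$.
\end{proof}

\begin{proposition}\label{initial}
Every measurable parabolic structure admits a compatible metric $\hp$.
\end{proposition}

We first normalize the frames. Divide $D^\circ$ into countably many measurable \emph{pieces}, each inside one chart, on which the set of pairs $(i,j)$ with $\alpha_i<\alpha_j$ is constant. After subdividing and permuting the trivialization, the matrix of $e^x$ factors near $x$ as $N_xL_x$. Here $(L_x)_{ij}=0$ when $\alpha_i<\alpha_j$, and $N_x$ takes values in the unipotent group
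\[
\mathcal U=\{N:\ (N-\id)_{ij}=0\text{ unless }\alpha_i<\alpha_j\}.
\]
By \eqref{same} we may drop $L_x$ and truncate $N_x$. So from now on $e^x=N_x$ is a $\mathcal U$-valued polynomial of uniformly bounded degree. Condition (W) still holds, by Remark \ref{indep}. On $\R^r$ we use the maximum norm.

\begin{lemma}\label{approx}
For each $\eta\in(0,1)$ there are a measurable map $\alpha^\eta:D^\circ\to\R^r$ and a metric $H'$ of polynomial growth, equal to $K$ near $\overline{B_0}$, such that
\begin{enumerate}
\item $|\alpha^\eta|\le C$ and $\int_D|\alpha^\eta-\alpha|\,dS\le C\eta$, with $C$ independent of $\eta$;
\item $\fint_{B_t(x)}\delta(H',H_{e^x,\alpha^\eta(x)})=o(|\log t|)$ for almost every $x$;
\item $G|\Phi(H')|\le C_\eta+G|\Phi(K)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: compact sets with a uniform estimate.} By slightly contracting $\alpha(x)$, we find for each $x$ a vector $\gamma\in\mathbb Q^r$ and a rational $\kappa\in(0,1)$ with
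\[
|\gamma-\alpha(x)|<\eta,\qquad 0\le\gamma_j-\gamma_i<\alpha_j(x)-\alpha_i(x)-2\kappa\quad\text{whenever }\alpha_i<\alpha_j .
\]
Subdivide the pieces into countably many measurable sets $S$ on which $\gamma,\kappa$ are constant and the coefficients of $N_x$ are bounded. For $\mathcal U$-valued functions consider the estimate
\begin{equation}\label{Ut}
|g_{ij}|\le Ct^{\gamma_j-\gamma_i+\kappa}\qquad(i\ne j).
\end{equation}
For bounded $t$ it is preserved by products and inverses, with a larger $C$.

By (W), for almost every $x\in S$, most $y\in D\cap B_t(x)$ lie in $S$ and are such that $N_x^{-1}N_y$ satisfies \eqref{Ut} on $B_t(x)$ with $C=1$. Apply Egorov's theorem along dyadic $t$. We obtain finitely many disjoint compact sets $A$, each inside one $S$, which cover $D$ up to measure $\eta$ and on which the proportion of such $y$ tends to $1$ uniformly.

We claim that
\begin{equation}\label{two}
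N_x^{-1}N_{x'}\text{ satisfies \eqref{Ut} on }B_t(x)\quad\text{for }x,x'\in A,\ |x-x'|\le t\le1 .
\end{equation}
Only small $|x-x'|$ matters. Take first the dyadic $t$ with $|x-x'|\le t<2|x-x'|$. Some $y$ is then good for both $x$ and $x'$. So $N_x^{-1}N_{x'}=(N_x^{-1}N_y)(N_{x'}^{-1}N_y)^{-1}$ satisfies \eqref{Ut} on $B_t(x)\cap B_t(x')$, and on $B_t(x)$ by the Remez inequality. For larger radii, use Cauchy's estimates for the Taylor coefficients of degree at most $\gamma_j-\gamma_i+\kappa$, and boundedness for the others. This proves \eqref{two}.

Put $\alpha^\eta=\gamma$ on each $A$ and $\alpha^\eta=0$ elsewhere. Then (1) holds.

\emph{Step 2: extension of the frames.} Fix one set $A$, work in a small neighbourhood of it, and let $\rho=\dist(\cdot,A)$. Let $\{\chi_Q\}$ be a Whitney partition of unity on the complement of $A$, and let $x_Q\in A$ be a point nearest to the cube $Q$. Put $N=\sum\chi_QN_{x_Q}$. It takes values in $\mathcal U$, which is an affine space. For $x\in A$ set
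\[
T_x=N_x^{-1}N=\sum\chi_Q\,N_x^{-1}N_{x_Q}.
\]
If $\chi_Q(p)\ne0$, then $|x_Q-p|\le C\rho(p)\le C|x-p|$. So by \eqref{two}, $T_x^{\pm1}$ satisfies \eqref{Ut} on $B_t(x)$. Let $b=N^{-1}\db N$. Since $N_x$ is holomorphic, $b=T_x^{-1}\db T_x$ for every $x\in A$. Take $x$ nearest to the point considered, and use Cauchy's estimates together with $|\nabla^k\chi_Q|\le C\rho^{-k}$. This gives
\begin{equation}\label{b}
|\nabla^kb_{ij}|\le C\rho^{\gamma_j-\gamma_i+\kappa-1-k}\qquad(k=0,1).
\end{equation}
Also $b_{ij}=0$ unless $\alpha_i<\alpha_j$, in which case $\gamma_i\le\gamma_j$.

\emph{Step 3: the metric.} Let $P=-2\pi G(1_A\,dS)$. It is smooth and $\Delta$-harmonic off $A$. We have $0\ge P\ge-2\pi G(dS)\ge\log|z|^2-C$, and the gradient bound for the kernel gives $|\nabla P|\le C/\rho$. Within distance $\rho(p)/2$ of $p$ there is a point with $|z|\ge\rho(p)/2$. Therefore $P\ge\log\rho^2-C$.

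Let $H'$ have the matrix $\diag(e^{\gamma_jP})$ in the frame $N$. In the corresponding unitary frame its connection form is
\[
\tfrac12\diag(\gamma_j)(\dd P-\db P)+\tilde b-\tilde b^*,\qquad \tilde b_{ij}=e^{(\gamma_i-\gamma_j)P/2}\,b_{ij}.
\]
The first term alone has zero mean curvature off $A$. By \eqref{b} and the bounds on $P$, we have $|\tilde b|\le C\rho^{\kappa-1}$ and $|\nabla\tilde b|\le C\rho^{\kappa-2}$. Hence
\[
|\Phi(H')|\le C\rho^{\kappa-2}\le C|z|^{\kappa-2}.
\]
Since $H'$ is smooth off $A$, we can glue these metrics to $K$ inside small disjoint neighbourhoods of the sets $A$. The result has polynomial growth. The measure $|z|^{\kappa-2}dV$ gives mass $O(t^{2n-2+\kappa})$ to balls of radius $t$, so its potential is bounded. This proves (3).

For $x\in A$, the bounds on $T_x^{\pm1}$ give
\[
\delta(H',H_{e^x,\gamma})\le C\big(1+|P-\log t^2|+\log(t/|z|)\big)\quad\text{on }B_t(x).
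\]
Since $\theta_P=1_A$, Lemma \ref{log} gives (2) at almost every $x\in A$. At points of $D^\circ$ outside the sets $A$, the metric $H'$ is smooth and (2) is clear.
\end{proof}

\begin{proof}[Proof of Proposition \ref{initial}]
Fix $\eta$ and take $H'$ from Lemma \ref{approx}. For large regular values $T$ of $\ell$, Theorem \ref{Dir} gives a metric $H_T$ on $\{\ell\le T\}\setminus B_0$ with $\Phi(H_T)=0$ and boundary value $H'$. By \eqref{Kato} and the maximum principle, $\delta(H_T,H')\le G|\Phi(H')|$. By Lemma \ref{compact}, a subsequence converges to a metric $H^\eta$ on $M\cap\Omega$ with
\[
\Phi(H^\eta)=0,\qquad\delta(H^\eta,H')\le G|\Phi(H')| .
\]
The right side is $O(\ell)$, is locally bounded off $Z$, and tends to zero at $\dd B_0$. So $H^\eta$ has polynomial growth, satisfies Lemma \ref{approx}(2), and has boundary value $K$ on $\dd B_0$.

These bounds depend on $\eta$, but a uniform one follows by comparison. The function $u=\delta(H^\eta,H^{\eta'})$ is subharmonic on $M\cap\Omega$ and vanishes on $\dd B_0$. The two model metrics at $x$ are diagonal in the same frame $e^x$, so $\theta_u\ge-|\alpha^\eta-\alpha^{\eta'}|$. Lemma \ref{log} and the maximum principle on $\Omega$ give
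\[
\delta(H^\eta,H^{\eta'})\le2\pi G\big(|\alpha^\eta-\alpha^{\eta'}|\,dS\big).
\]
By Lemma \ref{approx}(1), $H^\eta$ converges locally uniformly on $M\cap\Omega$ as $\eta\to0$. By Lemma \ref{compact} the limit $H^0$ is smooth, with $\Phi(H^0)=0$. Moreover
\[
\delta(H^0,H^\eta)\le2\pi G\big(|\alpha-\alpha^\eta|\,dS\big).
\]
Thus $H^0$ has polynomial growth, by \eqref{Gell}. Lemma \ref{log}, applied to the right side, gives for almost every $x$
\[
\limsup_{t\to0}\frac1{|\log t^2|}\fint_{B_t(x)}\delta(H^0,H_{e^x,\alpha(x)})\le2|\alpha(x)-\alpha^\eta(x)| .
\]
Along a sequence $\eta\to0$ the right side tends to zero almost everywhere. So $H^0$ has residue $\nu$. We obtain $\hp$ by gluing $H^0$ to $K$ near $\overline{B_0}$. Then $\Phi(\hp)$ has compact support in $M$.
\end{proof}

\section{Existence of the residue}

In this section we prove the converse of Proposition \ref{initial}.

\begin{theorem}\label{Fatou}
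Let $H$ be a smooth metric on $\eb|_M$ with polynomial growth and $|\Phi(H)|\in L^1$. Then $H$ has a residue, which is a measurable parabolic structure.
\end{theorem}

We shall orthogonalize a fixed frame and approximate the Gram-Schmidt coefficients by holomorphic polynomials. Their $\db$-derivatives are controlled only up to the exponential of a potential. This exponential need not be integrable on any ball, but it is integrable on most complex lines. The next lemma therefore solves the $\db$-equation on lines. It combines the solutions by interpolation on a random grid, as in low degree testing (compare \cite{RS}), and ends with Campanato's dyadic argument \cite{Ca}.

Let $\DD_t\subset\CC$ be the disc of radius $t$, and let $\pr_s:\CC^n\to\CC^{n-1}$ forget the coordinate $\zeta_s$. We write $B_t=B_t(0)$.

\begin{lemma}\label{scalar}
Let $D=\{\zeta_1+\dots+\zeta_n=0\}$. Let $\mu$ be a finite positive measure near $0\in\CC^n$ such that
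\begin{equation}\label{tube}
\eta(\rho):=\max_s\,\sup_{\tau>0}\ \tau^{2-2n}\mu\big(\DD_\rho^n\cap\{|\pr_s|<\tau\}\big)\longrightarrow0\qquad(\rho\to0).
\end{equation}
Put $U(p)=1+\int|p-p'|^{2-2n}d\mu(p')$, and let $\beta\ge0$ be a function with $\beta^2dV\le\mu$. Suppose that $c$ is smooth off $D$ near $0$ and that, for some $\gamma\ge0$,
\[
|c|\le e^{CU},\qquad|\db c|\le t^{\gamma-o(1)}\beta\, e^{CU}\qquad\text{on }B_t\setminus D,
\]
where $o(1)$ depends only on $t$. Then there is a holomorphic polynomial $q$ such that, for every $\varepsilon>0$, we have $|c-q|\le t^{\gamma-\varepsilon}$ on most of $B_t$.
\end{lemma}

\begin{proof}
By \eqref{tube}, $\mu(B_\tau)=o(\tau^{2n-2})$. Hence $\fint_{B_t}U=o(|\log t|)$, and we can take $q=0$ if $\gamma=0$. Let $\gamma>0$. Take $\varepsilon>0$ so small that $\gamma'=\gamma-\varepsilon(\gamma+3)$ is positive and $[\gamma',\gamma)$ contains no integer. Fix an integer $d$ with $\varepsilon(d+1)>\gamma$. Put
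\[
R=t^{1-\varepsilon},\qquad \eta=\eta(2R)+t,\qquad \mu'=\mu|_{\DD_{2R}^n}.
\]

\emph{Step 1: good lines.} Fix $s$ and put $\bar\mu=(\pr_s)_*\mu'$. Call the line over $y\in\DD_t^{n-1}$ \emph{good} if
\[
\bar\mu(B_\tau(y))\le\sqrt\eta\,\tau^{2n-2}\quad\text{for all }\tau>0 .
\]
For $\tau\ge t$ this follows from \eqref{tube} when $t$ is small. By the weak type maximal inequality for $\bar\mu|_{B_{Ct}}$, the proportion of lines which are not good is at most $C\sqrt\eta$.

Consider the disc $\DD_R$ in a good line. The potential of $\mu-\mu'$ is uniformly $o(|\log t|)$ on it. The potential of $\mu'$ is
\[
U'(p)=(2n-2)\int_0^\infty\mu'(B_\tau(p))\,\tau^{1-2n}\,d\tau .
\]
Let $T\ge0$. The range $\tau\ge Re^{-T}$ contributes at most $C+C\sqrt\eta\,T$. By Fubini's theorem,
\[
\int_{\DD_R}\mu'(B_\tau(p))\,dA(p)\le\pi\tau^2\bar\mu(B_\tau(y))\le\pi\tau^{2n}.
\]
So the contribution of $\tau\le Re^{-T}$ has mean at most $Ce^{-2T}$ on $\DD_R$. Hence $U'>C+1+C\sqrt\eta\,T$ on a proportion at most $Ce^{-2T}$ of the disc. Since $\eta\to0$, it follows that for each fixed $k$, uniformly over good lines,
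\begin{equation}\label{exp}
\fint_{\DD_R}e^{kU}\le t^{-o(1)} .
\end{equation}
By Lebesgue differentiation, we also have $\int_{\DD_R}\beta^2\,dA\le C$ on almost every good line.

\emph{Step 2: approximation on a good line.} By \eqref{exp} and H\"older's inequality,
\[
\Big(\fint_{\DD_R}|c|^2\Big)^{1/2}\le t^{-o(1)},\qquad\Big(\fint_{\DD_R}|\db c|^{3/2}\Big)^{2/3}\le R^{\gamma-1}t^{-o(1)} .
\]
Let $c'$ be the Cauchy transform of $\dd c/\dd\bar\zeta_s$ over $\DD_R$. Young's inequality gives $(\fint_{\DD_R}|c'|^2)^{1/2}\le R^\gamma t^{-o(1)}$. The function $c-c'$ is square integrable and holomorphic off at most one point, so it is holomorphic on $\DD_R$. On $\DD_t$ it differs from its Taylor polynomial $q_y$ of degree $d$ by at most $(t/R)^{d+1}t^{-o(1)}\le t^\gamma$. Thus
\[
\Big(\fint_{\DD_t}|c-q_y|^2\Big)^{1/2}\le t^\gamma+\frac Rt\,R^\gamma t^{-o(1)}\le t^{\gamma-\varepsilon(\gamma+1)-o(1)} .
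\]
Consequently most points of $\DD_t^n$ have the following property for all $s$ at once: the line through the point in direction $s$ is good, and $|c-q_y|\le t^{\gamma-\varepsilon(\gamma+2)}$ at the point. Call these points good.

\emph{Step 3: interpolation.} For each $s$ choose $\zeta_s$ and nodes $\zeta_s^0,\dots,\zeta_s^d$ independently and uniformly in $\DD_t$. Each of the $(d+2)^n$ points of the grid $\prod_s\{\zeta_s,\zeta_s^0,\dots,\zeta_s^d\}$ is uniformly distributed in $\DD_t^n$. So with probability $1-o(1)$ all grid points are good and the nodes are $t/|\log t|$ apart.

Let $I_s$ be Lagrange interpolation in the $s$-th variable at these nodes. Its basis polynomials are $O(|\log t|^d)$ on $\DD_t$, and it reproduces each $q_y$. Hence $|c-I_sc|\le C|\log t|^dt^{\gamma-\varepsilon(\gamma+2)}$ on the grid. The identity
\[
\id-I_1\cdots I_n=\sum_sI_1\cdots I_{s-1}(\id-I_s)
\]
gives $|c-I_1\cdots I_nc|\le t^{\gamma'}$ at $(\zeta_1,\dots,\zeta_n)$. By Fubini's theorem we can fix the nodes so that this holds for most $\zeta$. We obtain holomorphic polynomials $q^t$ of degree at most $nd$ with $|c-q^t|\le t^{\gamma'}$ on most of $\DD_t^n$.

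\emph{Step 4: one polynomial for all scales.} By the Remez inequality, $|q^t-q^{t/2}|\le Ct^{\gamma'}$ on $\DD^n_{t}$. So the coefficients of degree $k$ of this difference are $O(t^{\gamma'-k})$. Sum over dyadic $t$. For $k<\gamma'$, the coefficients of $q^t$ converge with error $O(t^{\gamma'-k})$. For $k>\gamma'$, they are $O(t^{\gamma'-k})$. The limits define a polynomial $q$ of degree less than $\gamma'$ with $|c-q|\le Ct^{\gamma'}$ on most of $B_t$. There is at most one such polynomial. As $[\gamma',\gamma)$ contains no integer, $q$ does not change when $\varepsilon$ decreases. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Fatou}]
We work near a point of $D^\circ$, with $\eb$ trivialized and with coordinates in which $z=\zeta_1+\dots+\zeta_n$.

\emph{Step 1: the weights.} For $0\le k\le r$ let $w_k=\log\tr\Lambda^kH$. This is the logarithm of the squared norm of a holomorphic section of a sum of copies of $\Lambda^k\eb$. So $\Delta w_k\ge-k|\Phi(H)|$ on $M$, and Lemma \ref{log} applies. Put
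\[
a_k=\theta_{w_k},\qquad\alpha_k=a_k-a_{k-1}.
\]
Up to a bounded error, $w_k-w_{k-1}$ is the logarithm of the $k$-th largest eigenvalue of $H$. By \eqref{mean}, $\alpha_1\le\dots\le\alpha_r$ almost everywhere.

For a basis $f_1,\dots,f_r$ of $\CC^r$, put $u_k=\log|f_1\wedge\dots\wedge f_k|_H^2$, and let $\Pi_k$ be the orthogonal projection onto the span of $f_1,\dots,f_k$. By \eqref{CW}, Lemma \ref{log} applies to $u_k$, and $|\db\Pi_k|_H^2$ is locally integrable across $D$. Since $u_k\le w_k+C$, we have $\theta_{u_k}\ge a_k$.

Choose $2^r$ generic bases. Decomposable vectors span $\Lambda^k\CC^r$, so any $\binom rk$ of the resulting vectors $f_1\wedge\dots\wedge f_k$ form a basis of that space. Then $w_k$ is at most a constant plus the maximum of the corresponding $u_k$. Hence, at almost every $x$, fewer than $\binom rk$ of our bases have $\theta_{u_k}(x)>a_k(x)$. Summing over $k$, we find a basis with
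\begin{equation}\label{generic}
\theta_{u_k}(x)=a_k(x)\quad\text{for all }k .
\end{equation}

\emph{Step 2: choice of the point.} On $M$, let $m$ be the sum of $|\Phi(H)|$ and of all the functions $|\Delta w_k|$, $|\Delta u_k|$, $|\db\Pi_k|_H^2$, for all $2^r$ bases. It is locally integrable across $D$. For $y\in D$ and large $l\in\mathbb N$, let $m_{s,l}(y)$ be the integral of $m$ over the part $|z|<1/l$ of the line through $y$ in direction $s$. Almost every $x$ is a Lebesgue point of all the $\theta_{w_k}$, $\theta_{u_k}$ and $m_{s,l}$, and satisfies $m_{s,l}(x)\to0$ as $l\to\infty$.

Fix such an $x$ and a basis satisfying \eqref{generic}. Take $x=0$, and write $a_k,\alpha_k$ for the values at $0$. On a small ball put
\[
\mu=m\,dV+\sum_k\big(|\theta_{w_k}-a_k|+|\theta_{u_k}-a_k|\big)\,dS .
\]
This measure satisfies \eqref{tube}. Indeed, given $\varepsilon$, choose $l$ with $m_{s,l}(0)<\varepsilon$. There is $\tau_0$ such that $\mu\{|z|<1/l,\ |\pr_s|<\tau\}\le C\varepsilon\tau^{2n-2}$ for $\tau\le\tau_0$. For small $\rho$, the polydisc $\DD_\rho^n$ lies in $\{|z|<1/l,\ |\pr_s|<\tau_0\}$.

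Let $P_k$ solve $\Delta P_k=2\pi\theta_{w_k}dS-k|\Phi(H)|$ near $0$. The Laplacian of each difference in the next formula is dominated by $C\mu$. So, with $U$ as in Lemma \ref{scalar}, we have near $0$
\begin{equation}\label{U}
\big|w_k-a_k\log|z|^2\big|+\big|u_k-a_k\log|z|^2\big|+\big|P_k-a_k\log|z|^2\big|\le CU .
\end{equation}
If $v$ is a nowhere zero holomorphic section of $\Lambda^k\eb$, then $\log|v|_H^2\le w_k+C$, so the density of $\log|v|_H^2$ is at least $\theta_{w_k}$. Therefore
\begin{equation}\label{sub}
\Delta(\log|v|_H^2-P_k)\ge0\quad\text{on a full neighbourhood of }0 .
\end{equation}

\emph{Step 3: the frame.} We construct by induction polynomial sections $v_j\in f_j+\sum_{i<j}\oo f_i$ such that, for every $\varepsilon>0$,
\begin{equation}\label{vj}
|v_j|_H\le t^{\alpha_j-\varepsilon}\quad\text{on most of }B_t .
\end{equation}
Since $\log|v_j|_H\le C\ell$ and $\fint_{B_t}\ell^2=O(|\log t|^2)$, this implies
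\begin{equation}\label{vjmean}
\fint_{B_t}\big(\log|v_j|_H-\alpha_j\log t\big)^+=o(|\log t|).
\end{equation}
By \eqref{U} we can take $v_1=f_1$. Given $v_1,\dots,v_{j-1}$, write
\[
\Pi_{j-1}f_j=\sum_{i<j}c_iv_i,\qquad f_j^\perp=f_j-\Pi_{j-1}f_j,\qquad|f_j^\perp|_H^2=e^{u_j-u_{j-1}} .
\]
Let $\hat v_i$ be the wedge product of the $v_k$ with $k<j$ and $k\ne i$. The coefficient of $v_i$ in a vector $\xi$ of the span of $v_1,\dots,v_{j-1}$ has modulus $|\xi\wedge\hat v_i|_H\,e^{-u_{j-1}/2}$. Hence
\[
|c_i|\le|f_j\wedge\hat v_i|_H\,e^{-u_{j-1}/2}\le Ce^{(w_{j-1}-u_{j-1})/2}\le e^{CU}.
\]
Since $\db\Pi_{j-1}$ vanishes on this span, $\sum_i\db c_i\,v_i=(\db\Pi_{j-1})f_j^\perp$. With $\beta=|\db\Pi_{j-1}|_H$, we get
\begin{equation}\label{dbc}
|\db c_i|\le C\beta\,e^{(u_j-u_{j-1})/2}\,|\hat v_i|_H\,e^{-u_{j-1}/2}.
\end{equation}

We need a bound for $|\hat v_i|_H$ at every point, and not only at most points. By \eqref{vjmean} and \eqref{U}, the positive part of
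\[
\log|\hat v_i|_H^2-P_{j-2}-(\alpha_{j-1}-\alpha_i)\log t^2
\]
has mean $o(|\log t|)$ on $B_{2t}$. By \eqref{sub} and the mean value inequality, this function is at most $o(|\log t|)$ on all of $B_t\setminus D$. Thus
\[
|\hat v_i|_H\le t^{\alpha_{j-1}-\alpha_i-o(1)}|z|^{a_{j-2}}e^{CU}\quad\text{on }B_t\setminus D .
\]
Insert this and \eqref{U} in \eqref{dbc}. Because $\alpha_j\ge\alpha_{j-1}$, we obtain on $B_t\setminus D$
\[
|\db c_i|\le t^{\alpha_{j-1}-\alpha_i-o(1)}|z|^{\alpha_j-\alpha_{j-1}}\beta\, e^{CU}\le t^{\alpha_j-\alpha_i-o(1)}\beta\, e^{CU}.
\]
Lemma \ref{scalar} with $\gamma=\alpha_j-\alpha_i$ gives polynomials $q_i$. Then
\[
v_j:=f_j-\sum_{i<j}q_iv_i=f_j^\perp+\sum_{i<j}(c_i-q_i)v_i
\]
satisfies \eqref{vj}. This completes the induction.

Put $h=H_{v,\alpha}^{-1}H$. By \eqref{vjmean}, $\log^+\tr h$ has mean $o(|\log t|)$ on $B_t$. By \eqref{U}, so does $|\log\det h|=|u_r-a_r\log|z|^2|$. Since $\delta(H,H_{v,\alpha})\le r\log^+\tr h+|\log\det h|$, we obtain \eqref{res} at $x$ with $e^x=v$.

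\emph{Step 4: conditions (M) and (W).} After truncation, $e^x=fN_x$, where $f$ is one of our bases and $N_x$ is a unipotent upper triangular polynomial matrix of uniformly bounded degree. For a Borel version of $\alpha$, the triples $(x,f,N)$ satisfying \eqref{res} form a Borel set. The Jankov-von Neumann selection theorem gives a measurable choice, so (M) holds.

Fix $\varepsilon>0$. By Egorov's theorem, almost all of $D$ is covered by countably many measurable sets $A$ on which $f$ is constant, $\alpha$ oscillates by less than $\varepsilon$, and \eqref{res} holds uniformly. Let $x,y\in A$ with $|x-y|<t$. Since $B_t(x)\subset B_{2t}(y)$, the function $\delta_{xy}=\delta(H_{e^x,\alpha(x)},H_{e^y,\alpha(y)})$ has mean $o(|\log t|)$ on $B_t(x)$, uniformly in $y$. So for small $t$, on at least half of this ball,
\[
|g_{ij}^{xy}|\le e^{\delta_{xy}/2}|z|^{\alpha_j(y)-\alpha_i(x)}\le t^{\alpha_j(x)-\alpha_i(x)-2\varepsilon}.
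\]
But $g^{xy}=N_x^{-1}N_y$ is a polynomial of bounded degree. By the Remez inequality the bound holds on the whole ball, with $3\varepsilon$ in place of $2\varepsilon$. Almost every $x$ is a density point of one of the sets $A$, and (W) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{types}]
The residue is defined by Theorem \ref{Fatou}, and mutually bounded metrics have the same residue. The resulting map is injective by Proposition \ref{compare} and surjective by Proposition \ref{initial}.
\end{proof}

\section{Analytic stability}

\begin{definition}
Let $H$ be a metric on $\eb|_M$ with $|\Phi(H)|\in L^1$. The \emph{analytic degree} of a saturated subsheaf $\vb\subset\eb|_M$, with orthogonal projection $\Pi^H$, is
\[
d(\vb,H)=\frac1{2\pi}\int_M\big(\tr(\Pi^H\Phi(H))-|\db\Pi^H|_H^2\big)\,dV\in[-\infty,\infty).
\]
The pair $(\eb|_M,H)$ is \emph{analytically stable} if $d(\vb,H)/\rank\vb<d(\eb,H)/r$ whenever $0<\rank\vb<r$.
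\end{definition}

\begin{theorem}[{\cite[Theorem 1.1]{ZZZ}, with zero Higgs field}]\label{ZZZ}
Let $(M,\omega)$ be a noncompact Gauduchon manifold with $|d\omega^{n-1}|\in L^2$. Assume:
\begin{itemize}
\item[(A1)] the volume is finite;
\item[(A2)] some nonnegative exhaustion function has bounded $\Delta$;
\item[(A3)] every bounded positive $f$ with $\Delta f\ge-B$ satisfies $\sup f\le C_B\,a(\int f)$, and satisfies $\Delta f=0$ if $B=0$. Here $a$ is a fixed increasing function with $a(0)=0$ and $a(s)=s$ for $s>1$.
\end{itemize}
If a holomorphic bundle is analytically stable for a metric $H_0$ with bounded $|\Phi(H_0)|$, then it has a Hermitian-Einstein metric which is mutually bounded with $H_0$.
\end{theorem}

\begin{lemma}\label{assume}
The manifold $M=\mbar\setminus\Sigma$ satisfies the hypotheses of Theorem \ref{ZZZ}.
\end{lemma}

\begin{proof}
Only (A2) and (A3) need an argument. Let $\tau$ be the sum of the volume measures of the irreducible components of $\Sigma$. By Lelong's inequality, $\tau(B_t(x))\ge ct^{2n-2}$ for $x\in\Sigma$ and small $t$. So the lower semicontinuous function $G\tau$ is infinite on $\Sigma$, and it is $\Delta$-harmonic elsewhere. Cutting it off near $\overline{B_0}$ gives (A2).

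For $f$ as in (A3) we have $\theta_f=0$, so $\Delta f\ge-B$ on $\mbar$ by Lemma \ref{log}. If $B=0$, then $f$ is constant. In general, the mean value inequality gives $\sup f\le C_B(t^{-2n}\int f+t^2)$ for all small $t$. So we can take $a(s)=\max(s,s^{1/(n+1)})$.
\end{proof}

The next proposition replaces the degree computations of \cite{LT25} and the extension lemma of \cite{LN}.

\begin{proposition}\label{degree}
Let $H$ be compatible with $\nu$, and let $\vb\subset\eb|_M$ be saturated. Then $d(\vb,H)$ is finite if and only if $\vb$ extends to a saturated subsheaf of $\eb$. In that case $d(\vb,H)=\pardeg_\omega\vb$. In particular, $\nu$ is stable if and only if $(\eb|_M,H)$ is analytically stable.
\end{proposition}

\begin{proof}
We first consider $K$. Suppose that $\vb$ extends, and let $k$ be its rank. On a further modification, $\det\vb$ defines a line subbundle of $\Lambda^k(\varpi^*\eb/\text{torsion})$, on which $K$ is smooth. It differs from $\varpi^*\det\vb$ by exceptional divisors, and these have degree zero against $\varpi^*\omega^{n-1}$. So $d(\vb,K)=\deg_\omega\vb$.

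Conversely, suppose that $d(\vb,K)$ is finite. Near a point of $D^\circ$, the map to the Grassmannian defined by $\vb$ has finite energy. On almost every disc of a family transverse to $D$ it has finite area, so it extends over the puncture. By Levi's extension theorem \cite[Chapter 1]{Siu}, a meromorphic function which extends meromorphically along almost all these discs extends across $D^\circ$. This applies to the ratios of the Pl\"ucker coordinates. After embedding $\eb$ locally in a free sheaf, these ratios also extend across $Z$, which has codimension at least two. They define the required extension of $\vb$.

Now let $u=\log(|v|_H^2/|v|_K^2)$, where $v$ is a local generator of $\det\vb$. It satisfies $|u|\le C\ell$ and is smooth outside an analytic set $Z_\vb\subset M$ of codimension at least two. By \eqref{CW},
\[
\Delta u=|\db\Pi^H|_H^2-|\db\Pi^K|_K^2-\tr(\Pi^H\Phi(H))+\tr(\Pi^K\Phi(K))\quad\text{on }M\setminus Z_\vb .
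\]
If one of the two analytic degrees is finite, then $\Delta u$ or $\Delta(-u)$ has an integrable lower bound. Apply Lemma \ref{log} first across $Z_\vb$ and then across $\Sigma$. It shows that both degrees are finite. Since $\Delta u$ has total mass zero on $\mbar$,
\[
d(\vb,H)=d(\vb,K)+\int_D\theta_u\,dS .
\]
Finally, $\theta_u(x)=\nu_x(\det\vb)$ almost everywhere, by \eqref{formula} and \eqref{mean}.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{degree}, the Einstein constant of a compatible Hermitian-Einstein metric is
\begin{equation}\label{lambda}
\lambda=\frac{2\pi\pardeg_\omega\eb}{r\int_MdV}.
\end{equation}

\emph{Existence.} Let $\nu$ be stable. Take $\hp$ from Proposition \ref{initial}. By Proposition \ref{degree} and Lemma \ref{assume}, Theorem \ref{ZZZ} gives a Hermitian-Einstein metric which is mutually bounded with $\hp$, and so is compatible with $\nu$. If $\nu$ is polystable, take the orthogonal sum of such metrics on the stable summands. It has polynomial growth and is Hermitian-Einstein by \eqref{lambda}. It has a residue by Theorem \ref{Fatou}, and this residue is $\nu$ by Lemma \ref{model} and \eqref{formula}.

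\emph{Polystability.} Let $H$ be Hermitian-Einstein with polynomial growth. By Theorem \ref{Fatou} it is compatible with a unique $\nu$. For a saturated $\vb\subset\eb$, Proposition \ref{degree} gives
\[
\pardeg_\omega\vb=\frac{\rank\vb}r\pardeg_\omega\eb-\frac1{2\pi}\int_M|\db\Pi^H|_H^2\,dV .
\]
If $\nu$ is not stable, then $\db\Pi^H=0$ for some proper nonzero $\vb$. The projection is bounded, so it extends holomorphically over $M$, and $|\Pi^H|_K\le e^{C\ell}$. Thus it has poles of bounded order along $D^\circ$. By reflexivity it is an endomorphism of $\eb(*D)$. We get an orthogonal splitting $\eb(*D)=\vb(*D)\oplus\vb'(*D)$, with $\vb'=\eb\cap\ker\Pi^H$. On both summands $H$ is Hermitian-Einstein with constant $\lambda$ and has polynomial growth. By induction on the rank, together with \eqref{formula} and \eqref{lambda}, $\nu$ is polystable.

\emph{Uniqueness.} Let $H$ and $H'=Hh$ be Hermitian-Einstein and compatible with $\nu$. They have the same constant, and they are mutually bounded by Proposition \ref{compare}. Regard the identity as a section $s$ of $\Hom((\eb,H),(\eb,H'))$. Then $|s|^2$ is bounded and $\Delta|s|^2=|\nabla s|^2$. By (A3), $\nabla s=0$. So the Chern connections agree and $h$ is parallel. Now $h^{\pm1/2}$ is holomorphic and $H$-bounded. As above it extends to $\eb(*D)$, and it preserves $\nu$ by \eqref{formula}. It carries one metric to the other. If $\nu$ is stable, Proposition \ref{degree} excludes proper parallel subbundles. So the connection is irreducible and $h$ is a scalar.
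\end{proof}

\begin{proof}[Proof of Corollary \ref{flags}]
Choose locally on $D_{reg}$ a $C^1$ frame $e(x)$ adapted to the flags. Let $e^x$ be the constant extension of $e(x)$ in a holomorphic trivialization. Then $g^{xy}=\id+O(t)$, which gives (W) because $\alpha_j-\alpha_i\le1$. So Theorem \ref{main} applies.

Suppose that the weights lie in $[0,1)$, and let $\Pi$ be the projection onto a summand of a polystable decomposition. Since $\nu_x(\Pi v)\ge\nu_x(v)$, the entries of $\Pi$ have order greater than $-1$ at almost every $x\in D$. So $\Pi$ has no pole, and it splits $\eb$ itself.
\end{proof}

\begin{remark}\label{recover}
Suppose that $D$ has simple normal crossings, the weights are constant, and near each point the flags are split by one holomorphic frame. The flat metric $\diag(\prod_i|z_i|^{2\alpha^i_j})$ is then locally compatible with $\nu$. By Proposition \ref{compare}, the Hermitian-Einstein metric is mutually bounded with it, also at the crossings. In the settings of \cite{LT25}, the initial metric constructed there is compatible in our sense. So Proposition \ref{compare} shows that, for Hermitian-Einstein metrics, our notion of compatibility agrees with theirs.
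\end{remark}

\begin{proof}[Proof of Corollary \ref{every}]
In a trivialization near a point of $D^\circ$, choose constant vectors $f_0,\dots,f_r$, any $r$ of which are independent. In a connected open part of $D^\circ$ inside this chart, choose disjoint measurable sets $A_0,\dots,A_r$ of the same measure $a>0$. On $A_i$ use a constant frame containing $f_i$, with weight $T>0$ on $f_i$ and weight $0$ on the other vectors. Elsewhere let all weights be $0$. Condition (W) follows from the Lebesgue density theorem. The slope of $\eb$ is $(\deg_\omega\eb+(r+1)aT)/r$.

Let $\vb$ be saturated of rank $k$, with $0<k<r$. For almost every $x\in A_i$ we have $\nu_x(\det\vb)\le T$, and $\nu_x(\det\vb)=0$ unless $f_i$ lies in the fibre of $\vb$ at $x$. If $f_i$ lies in the fibre on a set of positive measure, then by analyticity it does so at the general point of our connected set. This can happen for at most $k$ indices. Also $\deg_\omega\vb=d(\vb,K)\le C$, independently of $\vb$. So the slope of $\vb$ is at most $C+aT$, and the structure is stable for large $T$. Now apply Theorem \ref{main}; irreducibility was shown at the end of its proof.
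\end{proof}

We finish with the two sharpness statements. The first shows that $[0,1]$ cannot be replaced by a longer interval in Corollary \ref{flags}.

\begin{proposition}\label{gap}
Let $\nu$ be a measurable parabolic structure with $\alpha_{k+1}-\alpha_k>1$ almost everywhere on an open subset of $D^\circ$. Suppose that there the spaces $F_x=\langle e_{k+1}^x(x),\dots,e_r^x(x)\rangle$ agree almost everywhere with a $C^1$ subbundle $F$. Then $F$ is holomorphic.
\end{proposition}

\begin{proof}
Almost every $x$ is a density point of a set on which the matrices $e^y(y)^{\pm1}$ are bounded. By (W), for most $y\in D\cap B_t(x)$ we have $g_{ij}^{xy}=o(t)$ whenever $i\le k<j$. So $F_y$ is within $o(t)$ of $\langle e^x_{k+1}(y),\dots,e^x_r(y)\rangle$, which depends holomorphically on $y$. These two $C^1$ maps to the Grassmannian therefore have the same differential at $x$.
\end{proof}

\begin{proposition}\label{sharp}
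Let $\Sigma=D$, and let $\psi:[1,\infty)\to[0,\infty)$ satisfy $\psi(s)/s\to\infty$. There is a Hermitian-Einstein metric on $\oo^{\oplus2}|_M$ with $\delta(H,K)\le C+\psi(\ell)$ whose residue is the unstable structure with weights $0$ and $1/2$ on the two summands.
\end{proposition}

\begin{proof}
Let $\phi\ge1$ be nondecreasing and unbounded. Subdivide a cube in $D^\circ$ dyadically. At a sufficiently sparse infinite sequence of generations, discard half of the children of every remaining cube. This gives a compact null set carrying a probability measure $\tau$ with $\tau(B_t)\le Ct^{2n-2}\phi(|\log t|)$ for all small balls.

Put $c=\pi\int_DdS$ and $\lambda=c/\int_MdV$. Solve $\Delta u_1=c\tau-\lambda$ and $\Delta u_2=\pi\,dS-\lambda$ on $\mbar$. Then $H=\diag(e^{u_1},e^{u_2})$ is Hermitian-Einstein. It has the stated residue, because $u_1$ is smooth near almost every point of $D$ and $\theta_{u_2}=1/2$. The estimate for the Green kernel gives $|u_1|+|u_2|\le C\ell\,\phi(C_0\ell)$, with $C_0$ independent of $\phi$. Choose $\phi$ so that $s\phi(C_0s)=o(\psi(s))$.
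\end{proof}

\begin{remark}
Already in rank one, our metrics have infinite energy unless the weight is constant on each component of $D$. Indeed, if $F_H\in L^2$, then it extends across $D$ as a closed current. Locally it equals $\db\dd u'$ with $\Delta u'=-\lambda$, so $u'$ is smooth. For large $C$, the function $\log H-u'+C\log|z|^2$ is plurisubharmonic, and pluriharmonic off $D$. By the support theorem, its density along $D$ is locally constant.
\end{remark}

\section{Appendix}

\begin{lemma}[Functions of logarithmic growth]\label{log}
Let $Y\subset\mbar$ be open. Let $u$ be measurable with $|u|\le C\ell$, and suppose that $\Delta u\ge-f$ on $Y\cap M$ for some $f\in L^1_{loc}(Y)$. Then the measure $(\Delta u)|_M$ has locally finite mass in $Y$, and
\[
\Delta u=(\Delta u)|_M+2\pi\theta_u\,dS\quad\text{on }Y,\qquad\theta_u\in L^\infty(D\cap Y).
\]
For almost every $x\in D^\circ\cap Y$,
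\begin{equation}\label{mean}
\fint_{B_t(x)}|u-\theta_u(x)\log t^2|=o(|\log t|).
\end{equation}
The first assertion also holds, without the term in $dS$, when $u$ is locally bounded and $\Sigma$ is replaced by any analytic subset of $Y$ of codimension at least two.
\end{lemma}

\begin{proof}
Choose a smooth concave function $g$ with $g(s)=s$ for $s\le1/2$, with $g''<0$ on $[1,2]$, and with $g$ constant for $s\ge3$. The smooth functions $Tg(\ell/T)$ converge to $\ell$ in $L^1$ as $T\to\infty$. Taking Laplacians and using \eqref{ell}, we get the weak convergence of positive measures
\begin{equation}\label{weak}
-T^{-1}g''(\ell/T)\,|\dd\ell|^2\,dV\longrightarrow2\pi\,dS .
\end{equation}

Let $\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\chi_T=\chi(\ell/T)$. For $\varphi\in C_c^\infty(Y)$, integration by parts gives
\[
\int_M\varphi\chi_T\,\Delta u=\int u\,\chi_T\,\Delta^*\varphi\,dV+T^{-2}\int\varphi\, u\,\chi''(\ell/T)|\dd\ell|^2\,dV+o(1).
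\]
Indeed, $|u|\le2CT$ on the support of $d\chi_T$, so the omitted terms are bounded by a constant times $\int_{M\cap\{\ell\ge T\}}(|\nabla\ell|+|\Delta\ell|)$. By \eqref{weak}, the modulus of the second integral term has upper limit at most $C\int_D|\varphi|\,dS$.

Take $\varphi\ge0$ and apply monotone convergence to the positive measure $\Delta u+f$ on $M$. This proves that its mass is locally finite. For arbitrary $\varphi$ we then obtain
\[
\big|\langle\Delta u-(\Delta u)|_M,\varphi\rangle\big|\le C\int_D|\varphi|\,dS ,
\]
which gives the bounded density $\theta_u$.

This argument used only \eqref{ell} and the fact that $\ell\to\infty$ at $\Sigma$. For a set of codimension at least two with local equations $f_i$, it applies with $\ell=-\log\sum|f_i|^2$ and $dS=0$.

It remains to prove \eqref{mean}. Let $\mu$ be the total variation, near $x$, of
\[
\Delta\big(u-\theta_u(x)\log|z|^2\big)=(\Delta u)|_M+2\pi(\theta_u-\theta_u(x))\,dS .
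\]
The first measure on the right is singular with respect to $dS$. By differentiation of measures, $\mu(B_t(x))=o(t^{2n-2})$ for almost every $x$. The Green representation then gives
\[
\fint_{B_t(x)}\big|u-\theta_u(x)\log|z|^2\big|\le C+C\int\max(t,|p-x|)^{2-2n}\,d\mu(p)=o(|\log t|).
\]
Since $\log(t/|z|)$ has bounded mean on $B_t(x)$, this proves \eqref{mean}.
\end{proof}

The following theorem is due to Donaldson \cite{Do92} for K\"ahler metrics and to Zhang \cite{Zh} for Hermitian metrics.

\begin{theorem}[Dirichlet problem]\label{Dir}
A holomorphic vector bundle over a compact connected Hermitian manifold with nonempty smooth boundary has a unique metric $H$ with $\Phi(H)=0$ and with prescribed smooth boundary value.
\end{theorem}

The last lemma is standard. We include a proof for Hermitian base metrics.

\begin{lemma}[Interior compactness]\label{compact}
On an open subset of $M$, let $H_k$ satisfy $\Phi(H_k)=0$, with $\delta(H_k,K)$ locally uniformly bounded. Then a subsequence converges in $C^\infty_{loc}$.
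\end{lemma}

\begin{proof}
In a holomorphic frame the equation is elliptic and quadratic in the gradient, so a local gradient bound suffices. Suppose that there is none. Rescaling at suitable points of almost maximal gradient, we obtain a solution $H$ on Euclidean $\CC^n$ with $H^{\pm1}$ bounded and $\nabla H(0)\ne0$.

For each constant vector $v$, the function $|v|_H^2$ is bounded and subharmonic. So its means over $B_R$ tend to its supremum as $R\to\infty$. By polarization there is a constant metric $H_\infty$ with $\fint_{B_R}\delta(H,H_\infty)\to0$. But $\delta(H,H_\infty)$ is subharmonic by \eqref{Kato}. Hence $H=H_\infty$, a contradiction.
\end{proof}

\end{document}
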